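\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HS}{\mathrm{HS}}
\title{Simple Permutations Mix Even When They Are Public}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Choose a circuit of $T$ random simple permutations of $\{0,1\}^n$ and publish it. Let the only remaining randomness be one key bit XORed to the output of each gate. We prove that for every $k\le 2^n-2$, almost every circuit with $T\ge C(nk+n\log n)$ gates is then $\exp(-\Omega(T/\log n))$-close to $k$-wise independent. The number of gates is optimal up to the constant $C$. The error is so small that $O(nk\log n)$ gates give multiplicative error, and a distribution close to an exactly $k$-wise independent one. Earlier bounds for these two properties of random circuits were at least quadratic in $n$. We also prove that, for large $n$, the spectral gap of the associated random walk on $k$-tuples is exactly the same for all $2\le k\le 2^n-2$, and equals $(3/4+o(1))/n$.
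\end{abstract}

How much of a block cipher has to be secret? The gates and the wiring of DES or AES are public, and the key enters only through bits that are XORed onto wires. In the model of such ciphers proposed by Gowers~\cite{Go96}, every gate is random and secret. We show that almost $k$-wise independence does not require this. A typical circuit can be fixed once and for all, and one secret bit per gate is enough.

A second question concerns expansion. Let $P_k$ be the random walk on $k$-tuples of distinct points of $\{0,1\}^n$ that applies one random gate to all $k$ points in each step. Write $\tau(\eps)$ for its mixing time and $\gap(P_k)$ for its spectral gap. For $k=2^n-2$ this is the walk on a Cayley graph of the alternating group. Brodsky and Hoory~\cite{BH08} conjectured that the gap does not deteriorate with $k$, in the sense that it is always $\Omega(1/n)$. We show that from $k=2$ on it does not change at all.

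Our gates are the \emph{width $2$ simple permutations} of~\cite{Go96,HMMR05,BH08}. Such a gate is specified by three distinct wires, a \emph{target} $i$ and \emph{controls} $j,l$, and by one of the $16$ Boolean functions $h$ of two bits. It replaces $x_i$ by $x_i\oplus h(x_j,x_l)$. A \emph{circuit} is a sequence of $T$ gates. The corresponding \emph{keyed circuit} is the random permutation obtained by replacing the function $h_t$ of the $t$-th gate by $h_t\oplus\kappa_t$, where the key $\kappa\in\{0,1\}^T$ is uniformly distributed.

Improving on Gowers and on Hoory, Magen, Myers and Rackoff~\cite{HMMR05}, Brodsky and Hoory proved that $\tau(\eps)=\tilde O(n^2k^2\log(1/\eps))$ for $k\le2^{n/50}$,\footnote{Here $\tilde O$ hides powers of $\log(nk)$.} and that $1/\gap(P_k)=O(n^2k)$ for all $k$. He and O'Donnell~\cite{HO24} obtained $1/\gap(P_k)=\tilde O(nk)$. Gretta, He and Pelecanos~\cite{GHP25} obtained $\tau(\eps)=\tilde O(nk\log(1/\eps))$ for $k\le 2^{n/50}$. Chen et al.~\cite{CHH24}, who use arbitrary $3$-bit gates, bounded the inverse gap by $O(n^3)$ for all $k$ and by $O(n\log^3(nk))$ for $k=O(2^{n/6.1})$. This gives multiplicative error with $O(n^4k)$ and $\tilde O(n^2k)$ gates respectively. All these results average over the circuit. Public round functions with independent keys were studied by Liu, Tessaro and Vaikuntanathan~\cite{LTV21}. They proved almost pairwise independence for substitution-permutation networks, and higher independence when the rounds are generic permutations of the whole cube. Our results are the following.

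\begin{theorem}\label{main}
There are constants $c,C>0$ such that the following holds for all sufficiently large $n$, all $k\le2^n-2$ and all $T\ge C(nk+n\log n)$. For all but an $e^{-cT/n}$ fraction of the circuits with $T$ gates, the keyed circuit is $e^{-cT/\log n}$-close to $k$-wise independent.
\end{theorem}

\begin{theorem}\label{gapthm}
For all sufficiently large $n$ and all $2\le k\le 2^n-2$,
\[\gap(P_k)=\gap(P_2)=(3/4+o(1))/n .\]
\end{theorem}

In Theorem~\ref{main}, the number of gates and the fraction of excluded circuits are optimal up to the values of $c$ and $C$. For $k\ge2$ the exponent of the error is optimal up to the factor $\log n$ (see Section~\ref{odds}). Theorem~\ref{gapthm} is a statement of the same type as Aldous' spectral gap conjecture~\cite{CLR10}. For random \emph{quantum} circuits, Brown and Viola~\cite{BV10} computed an expansion in $1/n$ whose first term is independent of the moment, Baer and Haah~\cite{BaH26} found the order of the gap uniformly in the moment, and Dong and Fan~\cite{DF26} found exact gaps on a chain.

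Theorem~\ref{main} implies stronger forms of independence.

\begin{corollary}\label{strong}
With suitable constants and $\eps=e^{-cT/\log n}$, one may add the following to the conclusion of Theorem~\ref{main}.
\begin{enumerate}
\item[(a)] An adversary making $k$ adaptive queries to the keyed circuit and its inverse distinguishes it from a uniform permutation with advantage at most $\eps$.
\item[(b)] If $T\ge Cnk\log n$, then every transition probability between $k$-tuples is within a factor $1\pm\eps$ of uniform. Moreover, the keyed circuit is within total variation distance $\eps$ of an exactly $k$-wise independent permutation.
\end{enumerate}
\end{corollary}

Excluding some circuits is essential here: averaged over all circuits, multiplicative error needs $\Omega(n^2k)$ gates when $k\ge2$. Statements about total variation do survive averaging, and a random gate with a random key is just a random gate. So for the original model we get:

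\begin{corollary}\label{nokeys}
For all $k\le 2^n-2$ we have $\tau(\eps)=O(nk+n\log(n/\eps))$. A composition of $O(nk\log n+n\log(1/\eps))$ random gates is $\eps$-close to an exactly $k$-wise independent permutation. In particular, $\lfloor k/2\rfloor$ quantum queries to it and its inverse give advantage at most $\eps$.
\end{corollary}

Both proofs assign to a vector, in an arbitrary representation, an approximate \emph{support}: a set of wires outside of which it is invariant. For Theorem~\ref{gapthm} we show that the slowest eigenvectors are supported on single wires, and analyze one wire. For Theorem~\ref{main} we show that $n$ keyed gates contract vectors of large support by $2^{-\Omega(n)}$, and that in a typical circuit the support cannot be small at two times that are $O(n\log n)$ gates apart. This is in the spirit of the wide trail strategy of Daemen and Rijmen~\cite{DR02}. The main tool extends the overlap lemmas of~\cite{HO24,CHH24} to all representations and to subgroups in general position. As in Kassabov's work~\cite{Ka07}, we treat small and large representations separately and use Roichman's character bound for the large ones. For the small ones we use generic tuples, an idea from~\cite{BH08}.

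\section{Preliminaries}

Let $X=\{0,1\}^n$ and $N=2^n$, and let $G$ be the alternating group of $X$. We always assume that $n$ is large. The letters $c,C$ denote positive constants that may change from line to line. Permutations are composed from right to left.

Let $X^{(k)}$ be the set of $k$-tuples of distinct points, which we call \emph{rows}, and let $\pi$ be the uniform probability measure on it. Norms of functions on $X^{(k)}$ refer to $\pi$. The group acts by $(\sigma f)(\bx)=f(\sigma^{-1}\bx)$, and it is transitive on $X^{(k)}$ for $k\le N-2$. A random permutation $\sigma$ is \emph{$\eps$-close to $k$-wise independent} if, for every $\bx\in X^{(k)}$, the law of $\sigma\bx$ is within total variation distance $\eps$ of $\pi$. It is \emph{exactly} $k$-wise independent if this holds with $\eps=0$.

Representations are unitary and finite dimensional. We identify elements of the group algebra with the operators they induce, and estimates are uniform in the representation unless one is specified. For a subgroup $K$, the average $\Pi_K$ of its elements is the orthogonal projection onto the $K$-invariant vectors. Put $\Pi=\Pi_G$. For $R\subseteq[n]$ let $G_R\le G$ be the alternating group of $\{0,1\}^R$, acting on the wires in $R$. We abbreviate
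\[\Pi_R=\Pi_{G_R},\qquad E_S=\Pi_{[n]\setminus S}.\]
The \emph{operator of a circuit} is the average $M$, over the key, of the permutation that the keyed circuit computes. It is a contraction, and concatenating circuits multiplies their operators. A \emph{layer} is a sequence of $n$ gates.

The \emph{level} of an irreducible representation of $G$ is the least $j$ such that it occurs in $L^2(X^{(j)})$. Each irreducible representation of $G$ is contained in an irreducible representation $S^\lambda$ of the symmetric group whose first row $\lambda_1$ is at least as long as its first column. By Young's rule, the level is then at most $N-\lambda_1$. Apart from textbook facts we use two results.

\begin{theorem}[Coppersmith and Grossman~\cite{CG75}]\label{generate}
If $|R|\ge4$, the gates on the wires of $R$ generate $G_R$.
\end{theorem}

\begin{theorem}[Roichman~\cite{Ro96}]\label{roichman}
There are constants $b>0$ and $0<b'<1$ such that the following holds for $N>4$. If $\lambda$ is as above and $\sigma$ moves $s$ points, then $|\chi_\lambda(\sigma)|/\chi_\lambda(1)\le\max(\lambda_1/N,b')^{bs}$. In particular, this ratio is at most $\exp(-cs(N-\lambda_1)/N)$.
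\end{theorem}

\section{Composing projections}\label{tools}

This section describes our tools. Theorems~\ref{overlap}, \ref{energy} and~\ref{heavy} are proved in Sections~\ref{overlapsec} and~\ref{heavysec}.

Fix $\gamma\in(0,1/100]$. Constants may depend on $\gamma$, which will take only two absolute values. Put $q=N^{\gamma/100}$ and $\eta=N^{-10\gamma}$, and choose $\delta\in(0,10^{-8}]$ such that
\begin{equation}\label{delta}
\sum_{w\le\delta m}\binom mw2^w\le2^{\gamma m/200}\qquad\text{for all }m.
\end{equation}
A set of wires, or its indicator vector, is \emph{light} if it has at most $\delta n$ elements. There are at most $\sqrt q$ light sets, and each satisfies $2^{|S|}\le\sqrt q$.

A \emph{frame} is a bijection $X\to Y\times Z$ with $|Y|\le q$. The first coordinate of a point is its \emph{label}, and the points with a given second coordinate form a \emph{block}. The \emph{group} of the frame is the alternating group of $Z$, which permutes blocks and preserves labels. Given two frames, with label sets $Y,Y'$, a point is \emph{exceptional} if its two blocks have another point in common. The frames are
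\begin{itemize}
\item \emph{transverse} if each pair of labels is carried by $(1\pm\eta)N/(|Y||Y'|)$ points, and at most $\eta N$ points are exceptional;
\item \emph{weakly transverse} if each pair of labels is carried by at least $N/(2q^2)$ non-exceptional points.
\end{itemize}
The first property implies the second. For $\sigma\in G$ and light $S$, let $\cF(\sigma,S)$ be the frame $x\mapsto((\sigma x)_S,(\sigma x)_{[n]\setminus S})$. The projection of its group is $\sigma^{-1}E_S\sigma$.

\begin{theorem}\label{overlap}
Let $K,K'$ be the groups of two frames.
\begin{enumerate}
\item[(a)] If the frames are weakly transverse, then $\|\Pi_{K'}\Pi_K\|\le2^{-n^2}$ in every irreducible representation of level at least $N^{\gamma/2}$.
\item[(b)] If they are transverse, then $\|\Pi_{K'}\Pi_K-\Pi\|\le N^{-2\gamma}$ in every representation.
\item[(c)] If they are transverse, $k\le N-2$, and $U,U'\subseteq X^{(k)}$ are invariant under $K,K'$ respectively, then
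\[\pi(U\cap U'\cap W)\le\Theta\,\pi(U)\pi(U')+2^{-n^2}\sqrt{\pi(U)\pi(U')}.\]
For $k\le N^\gamma$, here $\Theta=2$ and $W$ is the set of tuples whose rows lie in distinct blocks of each frame. For $k>N^\gamma$, we take $\Theta=N^{2\sqrt k}$ and $W=X^{(k)}$.
\end{enumerate}
\end{theorem}

We now define supports. For $S\subseteq R\subseteq[n]$ and a real function $\phi$ on $\{0,\dots,|R|\}$, put
\[Q^R_S=\sum_{A\subseteq S}(-1)^{|S\setminus A|}\,\Pi_{R\setminus A},\qquad \phi[R]=\sum_{S\subseteq R}\phi(|S|)\,Q^R_S .\]
These operators are self-adjoint. By M\"obius inversion $\sum_{A\subseteq S}Q_A^R=\Pi_{R\setminus S}$, so the constant function $1$ gives the identity. One should think of $Q_S^R$ as the projection onto the vectors whose support in $R$ is exactly $S$. For $R=[n]$ we omit the superscript and put
\[\Lambda_w=\sum_{|S|\le w}Q_S,\qquad\Lambda=\Lambda_{\delta n}.\]
By~\eqref{delta}, for $w\le\delta n$ we can write
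\begin{equation}\label{coeff}
\Lambda_w=\sum_{|S|\le w}c_SE_S\qquad\text{with}\quad\sum|c_S|\le\sqrt q .
\end{equation}

\begin{lemma}\label{calculus}
Let $m=|R|$ be large, and write $A\approx B$ for $\|A-B\|=O(2^{-\gamma m/2})$.
\begin{enumerate}
\item[(a)] If $|S|,|S'|\le\delta m$, then $\Pi_{R\setminus S}Q^R_S=Q^R_S$, $\ Q^R_S\Pi_{R\setminus S'}\approx\one_{S\subseteq S'}Q^R_S$, and $Q_S^RQ^R_{S'}\approx\one_{S=S'}Q^R_S$.
\item[(b)] Let $\phi,\phi'$ take values in $[-1,1]$ and be constant above $\delta m$. Then $\phi[R]\phi'[R]\approx(\phi\phi')[R]$ and $\|\phi[R]\|\le1+O(2^{-\gamma m/2})$. If $\phi\ge0$ and $\phi(0)=0$, then $\phi[R]\ge-O(2^{-\gamma m/2})(I-\Pi_R)$.
\item[(c)] Let $R=[n]$ and $w+7\le\delta n$. If $A$ is an average of contractions in the group algebra, each involving at most $7$ wires, then $(I-\Lambda_{w+7})A\Lambda_w\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
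Consider the cube with wires $R\setminus(S\cap S')$, whose dimension is at least $m/2$. On it, the coordinate frames of the disjoint sets $S\setminus S'$ and $S'\setminus S$ are transverse. Theorem~\ref{overlap}(b) gives
\[\|\Pi_{R\setminus S}\Pi_{R\setminus S'}-\Pi_{R\setminus(S\cap S')}\|\le2^{-\gamma m}.\]
The first identity in (a) holds because $G_{R\setminus S}\le G_{R\setminus A}$ for $A\subseteq S$. Expanding the other two products gives the rest of (a), with errors at most $2^{|S|+|S'|-\gamma m}$. By~\eqref{delta}, even the sum of these errors over all $S,S'$ is at most $2^{-0.99\gamma m}$.

For (b), write $\phi[R]=\phi(m)I+\sum_{|S|\le\delta m}(\phi(|S|)-\phi(m))Q^R_S$ and multiply out. If $\phi\ge0$, then $\phi[R]\approx(\sqrt\phi\,[R])^2\ge0$. Applied to $(1\pm\phi)/2$, this gives the norm bound. The last claim follows since $\phi[R]\Pi_R=\phi(0)\Pi_R$.

For (c), an operator $A$ involving only the wires $\omega$ satisfies $AE_S=E_{S\cup\omega}AE_S$. If $|S|\le w$, summing the second relation in (a) gives $\|(I-\Lambda_{w+7})E_{S\cup\omega}\|\le qN^{-\gamma}$. Now use~\eqref{coeff}.
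\end{proof}

The next theorem says that a small random set of wires detects the support, in proportion to its size. Let $\Psi(y)=1-(1-2y/\delta)_+^2$, where $z_+=\max(z,0)$, and let $\Psi_R=\sum_{S\subseteq R}\Psi(|S|/|R|)Q^R_S$. Note that $\Psi(y)\ge y$ on $[0,1]$ and that $\Psi(y)=1$ for $y\ge\delta/2$.

\begin{theorem}\label{energy}
There is a constant $m_0\ge7$ such that $\Psi_{[n]}\le4\,\Ex_R(I-\Pi_R)$, where $R$ is a random set of $m_0$ wires.
\end{theorem}

Finally, one keyed layer destroys the part of a vector that has large support.

\begin{theorem}\label{heavy}
Let $M$ be the operator of a random layer. Then $\Ex\|M(I-\Lambda)v\|^2\le N^{-c}\|v\|^2$ for every vector $v$ in every representation.
\end{theorem}

\section{Proof of Theorem~\ref{gapthm}}

In this section $\gamma=1/100$. Let $H=n\,\Ex_g(I-g)$, where $g$ is a random gate. Gates are involutions, so each $I-g$ is positive semidefinite. The number $n\gap(P_k)$ is the least eigenvalue of $H$ on the nontrivial constituents of $L^2(X^{(k)})$. For a nontrivial irreducible representation, put $\lambda^*=3/4$ if its level is $1$ or $2$, and $\lambda^*=27/32$ otherwise.

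\begin{lemma}\label{alleigen}
In a nontrivial irreducible representation, $H\ge\lambda^*-o(1)$.
\end{lemma}

This implies the theorem. Indeed, the function $f(x,x')=(-1)^{x_1+x_1'}$ on $X^{(2)}$ has mean $o(1)$. A gate changes it exactly when the target is wire $1$ and $h$ differs on the two rows. This has probability $(3/8+o(1))/n$, so $\ip f{Hf}=3/4+o(1)$. Together with the lemma we get $n\gap(P_2)=3/4+o(1)$. Every constituent of $L^2(X^{(2)})$ occurs in $L^2(X^{(k)})$. The other constituents have level at least $3$, and since $27/32>3/4$ they do not affect the gap.

We first treat vectors supported on one wire.

\begin{lemma}\label{onewire}
In a nontrivial irreducible representation, every $v$ with $E_{\{i\}}v=v$ satisfies $\ip v{Hv}\ge(\lambda^*-o(1))\|v\|^2$.
\end{lemma}

\begin{proof}
Write $E=E_{\{i\}}$. Let $\cT$ and $\cC$ be the averages of $EgE$ over the gates in which $i$ is the target and a control, respectively. Gates that avoid $i$ fix $v$, so
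\[EHE=(E-\cT)+2(E-\cC).\]

Suppose first that the level is at most $N^\gamma$, and realize the representation in $L^2(X^{(k)})$ with $k\le N^\gamma$. The range of $E$ consists of the functions on the orbits of $G_{[n]\setminus\{i\}}$, and $\cT,\cC$ are reversible Markov chains on these orbits. An orbit is specified by the $i$-th column $y\in\{0,1\}^k$, together with the matching formed by the pairs of rows that agree off wire $i$. Call a matched pair or an unmatched row a \emph{cluster}. In a random tuple of the orbit, the values of the clusters off wire $i$ are within total variation distance $O(k^2/N)=o(1)$ of independent uniform strings.

The chain $\cC$ preserves $y$. From every orbit it creates a new matched pair with probability $O(k^2/N)$. By Schur's test, these transitions form an operator of norm $o(1)$. So do the transitions that only break pairs, since their reverses create pairs. Thus $\cC$ is diagonal up to $o(1)$ in norm. Its diagonal entries are at most $1$, and at most $1/2$ when the matching is nonempty, because a random $h$ breaks a given pair with probability $1/2$.

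The chain $\cT$ preserves the matching. Up to $o(1)$ in each row of its symmetric transition matrix, and hence in norm, it chooses $p=0,\frac14,\frac12,\frac34,1$ with probabilities $\frac1{16},\frac4{16},\frac6{16},\frac4{16},\frac1{16}$ and then flips bit $i$ of each cluster independently with probability $p$. The eigenfunctions of this chain are parities of $z$ clusters, with eigenvalue $\Ex(1-2p)^z$. This eigenvalue is $1$ for $z=0$, it is $1/4$ for $z=2$, and it is at most $5/32$ otherwise.

Let $J_z$ be the projection onto the span of the parities of $z$ bits of $y$, restricted to the empty matching. We have shown that
\[EHE\ge\tfrac{27}{32}(E-J_0)-\tfrac3{32}J_2-o(1).\]
Given any $y$, the matching of a random tuple is empty with probability $1-o(1)$. Hence a unit vector in the range of $J_z$, for $z=0,2$, is within $o(1)$ of a sum of functions of $z$ rows. So $\|J_0v\|=o(\|v\|)$, and $\|J_2v\|=o(\|v\|)$ if the level is at least $3$. This proves the lemma in the first case.

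Now let the level exceed $N^\gamma$. Define $\cT'$ like $\cT$, using only the $14$ nonconstant functions $h$. Define $\cC'$ like $\cC$, using only the $12$ functions that depend on wire $i$. Dropping nonnegative terms,
\[EHE\ge\tfrac78(2E-\cT'-\cC').\]
The product $\cT'\cC'$ is the average of $E\sigma E$ over $\sigma=g\tau g'$, where $g,g'$ are gates of these two kinds and $\tau$ is uniform in $G_{[n]\setminus\{i\}}$. Consider the frames $\cF(1,\{i\})$ and $\cF(\sigma,\{i\})$. A point is non-exceptional exactly when flipping its $i$-th bit changes the value of the function of $g'$. For each value of $x_i$ there are at least $N/4$ such points. The map $\tau g'$ sends them to a uniformly random subset, of the same size, of their half of the cube. The gate $g$ flips bit $i$ on between $1/4$ and $3/4$ of that half. By Chebyshev's inequality, with probability $1-o(1)$ each pair of labels is carried by at least $N/32$ non-exceptional points.

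Theorem~\ref{overlap}(a) therefore gives $\|\cT'\cC'\|=o(1)$. Both factors are self-adjoint contractions, so $\|\cT'+\cC'\|^s\le2+o(1)$ for every fixed $s$. Thus $\|\cT'+\cC'\|\le1+o(1)$, and $\ip v{Hv}\ge(7/8-o(1))\|v\|^2$.
\end{proof}

\begin{proof}(of Lemma~\ref{alleigen})
Let $v$ be a unit eigenvector of $H$ with eigenvalue $\lambda\le1$. For $|R|=m_0$, the group $G_R$ is a fixed finite group. So Theorem~\ref{generate} gives $I-\Pi_R\le C\,\Ex(I-g)$, with the average taken over the gates on $R$. By Theorem~\ref{energy}, $\Psi_{[n]}\le CH/n$. Since $\Psi(y)\ge y$, Lemma~\ref{calculus}(b) yields $\ip v{(I-\Lambda_w)v}\le C/w+o(1)$. Fix a constant $w$ for which this is at most $1/2$.

Put $v_S=Q_Sv$. Only polynomially many sets $S$ will appear, so exponentially small errors can be ignored. By Lemma~\ref{calculus}, we have $\sum_{|S|\le w}\|v_S\|^2\ge1/2-o(1)$ and $\sum_{|S|\le w+7}\|v_S\|^2\le1+o(1)$. Computing $\ip{\Lambda_wv}{Hv}$ in two ways, and using part (c) of that lemma, we get
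\begin{equation}\label{twoways}
\lambda\sum_{|S|\le w}\|v_S\|^2=\sum_{|S|\le w}\ \sum_{|S'|\le w+7}\ip{v_S}{Hv_{S'}}+o(1).
\end{equation}

We claim that the terms with $S\ne S'$ contribute $o(1)$. The number $\ip{v_S}{(I-g)v_{S'}}$ is zero unless the gate $g$ touches both $S$ and $S'$. By Lemma~\ref{calculus}(a), it is exponentially small unless $g$ touches every wire of $S\triangle S'$.

It is also exponentially small if $S'\setminus S=\{i\}$, $S\setminus S'=\{j\}$ and $g$ avoids $S\cap S'$. Indeed, flipping any input bit of a gate flips the same output bit. So, on the cube without the wires $S\cap S'$, the pair $(x_i,(gx)_j)$ is uniform and the frames $\cF(1,\{i\})$, $\cF(g,\{j\})$ have no exceptional point. Theorem~\ref{overlap}(b) gives $E_SgE_{S'}\approx E_{S\cap S'}$, and $E_{S\cap S'}v_S\approx0$.

Let $d=|S\triangle S'|\in\{1,2,3\}$. The gates that remain form an $O(n^{-2})$ fraction of all gates if $d=1$, and an $O(n^{-3})$ fraction if $d=2,3$. Fix $a=|S\setminus S'|$ and $a'=|S'\setminus S|$. Each $S$ has $O(n^{a'})$ partners and each $S'$ has $O(n^a)$ partners, so $\sum\|v_S\|\|v_{S'}\|=O(n^{d/2})$ by Cauchy--Schwarz. Including the factor $n$ in $H$, the total is $O(n^{-1/2})$. This proves the claim.

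For the diagonal terms, note that $v_\emptyset=0$ and that Lemma~\ref{onewire} applies when $|S|=1$. If $|S|\ge2$, keep only the gates that meet $S$ in exactly one wire $i$. Put $R=([n]\setminus S)\cup\{i\}$. The vector $v_S$ is invariant under $G_{R\setminus\{i\}}$, and $\Pi_Rv_S\approx0$. We may therefore apply Lemma~\ref{onewire} to the constituents of the restriction to $G_R$. Summing over $i$ gives $\ip{v_S}{Hv_S}\ge(3|S|/4-o(1))\|v_S\|^2$, up to an exponentially small error. Now~\eqref{twoways} gives $\lambda\ge\lambda^*-o(1)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We use two lemmas about the operator $M$ of a random circuit with $T$ gates. The first gives the rate at which the error decays. By itself it would require about $nk\log n$ gates. The second shows that most of the entropy of a tuple is created faster, at a constant rate per gate. Let $\Delta_\bx$ denote the density of the point mass at $\bx\in X^{(k)}$.

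\begin{lemma}\label{contract}
For $T\ge Cn\log n$ there is a set $\cG_T$, containing all but an $e^{-cT/n}$ fraction of the circuits, such that $\Ex[\one_{\cG_T}\|Mv\|^2]\le e^{-cT/\log n}\|v\|^2$ in every representation, whenever $\Pi v=0$.
\end{lemma}

\begin{lemma}\label{condense}
There is a constant $C_1$ such that the following holds for $k\le N-2$ and $T\ge C(nk+n\log n)$, with $\Xi=T\,2^{C_1(n+nk/\log n)}$. With probability at least $1-e^{-cT/n}$,
\[\|(M\Delta_\bx-\Xi)_+\|_1\le e^{-cT/\log n}\qquad\text{for all }\bx\in X^{(k)}.\]
\end{lemma}

To deduce the theorem, cut the circuit into three nearly equal parts, so that $M=M_3M_2M_1$. For $i=1,2$ define the linear operator $\tilde M_i$ by $\tilde M_i\Delta_\bx=\min(M_i\Delta_\bx,\Xi)$. Then $\|\tilde M_1\Delta_\bx\|_2^2\le\Xi$, and the Hilbert--Schmidt norm of $\tilde M_2$ satisfies $\|\tilde M_2\|_\HS^2\le\Xi$. If the first two parts satisfy Lemma~\ref{condense}, each truncation loses mass at most $e^{-cT/\log n}$. In that case, for every $\bx$,
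\[\|M\Delta_\bx-1\|_1\le4e^{-cT/\log n}+\sqrt\Xi\;\|M_3(I-\Pi)\tilde M_2\|_\HS .\]
Apply Lemma~\ref{contract} to the third part and to each column of $(I-\Pi)\tilde M_2$. On the good set of that lemma, the square of the last term has expectation at most $\Xi^2e^{-cT/\log n}$. If the constant $C$ in Theorem~\ref{main} is large enough, this is at most $e^{-cT/(2\log n)}$. Markov's inequality completes the proof.

\medskip
Both lemmas rest on a weak bound for differential and linear probabilities. For a permutation $\sigma$ and $u,u'\in X$, let
\[d_\sigma(u,u')=\Pr_x[\sigma x\oplus\sigma(x\oplus u)=u'],\qquad
\ell_\sigma(u,u')=\big(\Ex_x(-1)^{u\cdot x+u'\cdot\sigma x}\big)^2.\]
The next lemma is proved in Section~\ref{odds}.

\begin{lemma}\label{difflin}
There are an absolute constant $a\in(0,1/2]$, an integer $L_0=\Theta(\log n)$, and a set $\cG$ containing all but an $n^{-6}$ fraction of the circuits with $L_0$ layers, with the following property. If $\sigma$ is computed by a random circuit from $\cG$ with a random key, then
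\begin{equation}\label{dl}
\Ex\,d_\sigma(u,u')\le N^{-a}\quad\text{and}\quad\Ex\,\ell_\sigma(u,u')\le N^{-a}\qquad\text{for all }u,u'\ne0.
\end{equation}
\end{lemma}

For the rest of this section $\gamma=a/100$. Call $\sigma$ \emph{scrambling} if $\cF(1,S)$ and $\cF(\sigma,S')$ are transverse for all light $S,S'$.

\begin{lemma}\label{scramble}
A random permutation satisfying~\eqref{dl} is scrambling with probability at least $1-N^{-\gamma}$.
\end{lemma}

\begin{proof}
By Markov's inequality, except with probability $2qN^{-50\gamma}$, both $d_\sigma(u,u')$ and $\ell_\sigma(u,u')$ are at most $N^{-50\gamma}$ for all light $u,u'\neq0$. The fraction of exceptional points is then at most $qN^{-50\gamma}\le\eta$. The correlations in which exactly one of $u,u'$ is zero vanish. So, by Fourier inversion, the law of $(x_S,(\sigma x)_{S'})$ is uniform up to a relative error $qN^{-25\gamma}\le\eta$.
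\end{proof}

\begin{proof}(of Lemma~\ref{contract})
We may assume that the representation has no invariant vectors. A \emph{round} consists of $L_0+1$ layers, and it is \emph{good} if its first $L_0$ layers belong to $\cG$. Write the operator of a random good round as $M''M'$, where $M''$ comes from the last layer. Then
\[M''M'v=M''M'(I-\Lambda)v+M''(I-\Lambda)M'\Lambda v+M''\Lambda M'\Lambda v.\]
Each term has expected squared norm at most $N^{-c}\|v\|^2$. For the first, apply Theorem~\ref{heavy} to the first layer, noting that conditioning on $\cG$ costs at most a factor $2$. For the second, apply it to the last layer. For the third, Theorem~\ref{overlap}(b) and~\eqref{coeff} give $\|\Lambda\sigma\Lambda\|\le qN^{-2\gamma}$ for scrambling $\sigma$. The other $\sigma$ have probability at most $N^{-\gamma}$, and satisfy $\|\Lambda\sigma\Lambda\|\le2$.

The circuit contains $m=\Theta(T/(n\log n))$ complete rounds. Let $\cG_T$ be the event that at least half of them are good. It fails with probability at most $2^mn^{-3m}\le e^{-cT/n}$. Given which rounds are good, the rounds are still independent. Hence $\Ex[\one_{\cG_T}\|Mv\|^2]\le N^{-cm}\|v\|^2$, as required.
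\end{proof}

Call a circuit \emph{pairwise uniform} if, when it is keyed, all its transition probabilities on $X^{(2)}$ are within $N^{-3}$ of $1/(N(N-1))$. Sum Lemma~\ref{contract} over an orthonormal basis of the mean zero functions on $X^{(2)}$ and use Markov's inequality. This gives an $L=\Theta(\log n)$ such that a random circuit of $L$ layers is pairwise uniform with probability at least $1-n^{-4}$. For a pairwise uniform circuit, the averages of $d_\sigma(u,u')$ and $\ell_\sigma(u,u')$ over the key are at most $4/N$ for $u,u'\ne0$. For $\ell_\sigma$ this is seen by expanding the square as an average over pairs of inputs. Thus Lemma~\ref{scramble} applies to it.

A \emph{stage} consists of $3L$ layers. It is \emph{good} if every $L$ consecutive layers in it are pairwise uniform, which has probability at least $1-n^{-3}$. We measure the progress of a stage in the $p$-norm, with $p=1+1/L$. Let $\Theta$ be as in Theorem~\ref{overlap}(c).

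\begin{lemma}\label{sets}
Fix a nonempty $A\subseteq X^{(k)}$, and let $M$ be the operator of a random stage. Except with probability $N^{-cL}$, either the stage is not good or
\[\big\|\big(M\one_A-N^6\Theta\pi(A)\big)_+\big\|_p^p\le N^{-c}\pi(A).\]
\end{lemma}

\begin{proof}
Let $M_t$ be the operator of the $t$-th layer, and let $f_t=M_t\cdots M_1\one_A$. The values of $f_t$ are multiples of $2^{-3Ln}$ in $[0,1]$. For $0\le i\le3Ln$ and light $S$ define
\[B_{t,i}=\{2^{-i}\le f_t<2^{1-i}\},\qquad U_{t,i,S}=\{E_S\one_{B_{t,i}}\ge1/N\},\qquad F_{t,i}=B_{t,i}\setminus\bigcup_SU_{t,i,S}.\]
By Markov's inequality, $\pi(B_{t,i})\le2^i\pi(A)$ and $\pi(U_{t,i,S})\le N2^i\pi(A)$. The set $U_{t,i,S}$ is invariant under $G_{[n]\setminus S}$.

For $F=F_{t,i}$ we have $\|E_S\one_F\|^2=\ip{\one_F}{E_S\one_F}\le\|\one_F\|^2/N$, and so $\|\Lambda\one_F\|^2\le(q/N)\|\one_F\|^2$. By Theorem~\ref{heavy} there is a constant $b\in(0,1/10)$ such that, given the first $t$ layers, $\Ex\|M_{t+1}\one_F\|^2\le N^{-10b}\|\one_F\|^2$. Say that layer $t+1$ \emph{fails} if $\|M_{t+1}\one_{F_{t,i}}\|>N^{-4b}\|\one_{F_{t,i}}\|$ for some $i$. Given the past, this has probability at most $N^{-b}$. So the probability that at least $L/2$ layers fail is at most $2^{3L}N^{-bL/2}\le N^{-cL}$.

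Now fix a good stage in which fewer than $L/2$ layers fail. Start from a uniform element of $A$, choose a random key, and let $\bx_t$ be the tuple after $t$ layers. Its density is $f_t/\pi(A)$. Define $Z_t$ by $\bx_t\in B_{t,Z_t}$. Call the time $t$ \emph{free} if $\bx_t\in F_{t,Z_t}$, and \emph{trapped} otherwise. We claim that with probability $1-N^{-c}$ the following all hold.
\begin{enumerate}
\item[(i)] $Z_t\ge Z_s-bn$ whenever $s<t$.
\item[(ii)] If $t$ is free and layer $t+1$ does not fail, then $Z_{t+1}\ge Z_t+3bn$.
\item[(iii)] If $L\le t<2L$ and both $t$ and $t+L$ are trapped, then $2^{-Z_{t+L}}\le N^5\Theta\pi(A)$.
\end{enumerate}
There are only polynomially many choices for the times and for the values $i,i'$ of $Z$ at these times, so we may fix them. For (i), the operators are doubly stochastic, and hence
\[\Pr[Z_s=i,\ Z_t=i']\le2^{1-i}\pi(B_{t,i'})/\pi(A)\le2^{1+i'-i}.\]
For (ii), if layer $t+1$ does not fail, then
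\[\Pr[\bx_t\in F_{t,i},\ Z_{t+1}=i']\le\frac{2^{1-i}}{\pi(A)}\ip{\one_{B_{t+1,i'}}}{M_{t+1}\one_{F_{t,i}}}\le2N^{-4b}\,2^{(i'-i)/2}.\]
Both bounds are at most $2N^{-b}$ when $i,i'$ violate the claim.

For (iii), let $\sigma$ be the permutation computed by the keyed layers $t+1,\dots,t+L$. It is independent of $\bx_t$, and it is scrambling except with probability $N^{-\gamma}$. If $k\le N^\gamma$, then by pairwise uniformity, except with probability $N^{-1/2}$, no two rows of $\bx_t$ or of $\bx_{t+L}$ differ by a light vector. So for every $k$ we may assume that $\bx_t$ lies in the set $W$ of Theorem~\ref{overlap}(c), for all the pairs of frames $\cF(1,S)$, $\cF(\sigma,S')$. Fix a scrambling $\sigma$ and light $S,S'$. By that theorem,
\[\Pr\big[\bx_t\in B_{t,i}\cap U_{t,i,S}\cap\sigma^{-1}U_{t+L,i',S'}\cap W\big]\le2N^2\,\Theta\,2^{i'}\pi(A)+2N\,2^{-n^2+(i'-i)/2}.\]
If $2^{-i'}>N^5\Theta\pi(A)$, this is at most $3N^{-3}$. Summing over the at most $q$ pairs $S,S'$ proves the claim.

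Suppose that (i)--(iii) hold. If $t$ and $t+L$ are both trapped for some $L\le t<2L$, then (iii) and (i) give $f_{3L}(\bx_{3L})\le N^6\Theta\pi(A)$. Otherwise at least $L$ of the times in $[L,3L)$ are free. Then at least $L/2$ layers raise $Z$ by at least $3bn$. By (i), at most $bn$ is lost between one such layer and the next, or after the last one. So $Z_{3L}\ge bnL$ and $f_{3L}(\bx_{3L})^{1/L}\le2N^{-b}$. The left hand side in the lemma is therefore at most
\[\pi(A)\,\Ex\Big[f_{3L}(\bx_{3L})^{1/L}\;\one\{f_{3L}(\bx_{3L})>N^6\Theta\pi(A)\}\Big]\le\pi(A)\,(2N^{-b}+N^{-c}).\qedhere\]
\end{proof}

\begin{proof}(of Lemma~\ref{condense})
Put $\Theta'=3N^6\Theta$. Fix $f\ge0$ with $\|f\|_1\le1$, and let $A_i=\{2^{i-1}<f\le2^i\}$ for $1\le i\le nk$. Then $f\le1+\sum2^i\one_{A_i}$ and $\sum2^i\pi(A_i)\le2$. So the operator $M'$ of any stage satisfies
\[(M'f-\Theta')_+\le\sum_i2^i\big(M'\one_{A_i}-N^6\Theta\pi(A_i)\big)_+ .\]
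Apply Lemma~\ref{sets} to the at most $nk\le N^2$ nonempty sets $A_i$. By H\"older's inequality, the $p$-th power of the sum exceeds the sum of the $p$-th powers by a factor of at most $(nk)^{p-1}\le N^{2/L}$. Hence, except with probability $N^{-cL}$, either the stage is not good or
\begin{equation}\label{pstep}
\|(M'f-\Theta')_+\|_p^p\le N^{-c}\|f\|_p^p .
\end{equation}

The circuit contains $m=\lfloor T/(3Ln)\rfloor$ complete stages, with operators $M'_1,\dots,M'_m$. For a given $\bx$, put $f_0=\Delta_\bx$ and $f_s=(M'_sf_{s-1}-\Theta')_+$. All norms of $f_s$ are nonincreasing in $s$, and by induction $M_m'\cdots M_1'\Delta_\bx\le f_m+m\Theta'$.

At least half of the stages are good, except with probability $2^mn^{-3m/2}$. The probability that, for some $\bx$, at least $m/4$ good stages $s$ violate~\eqref{pstep} with $f=f_{s-1}$ is at most $N^k2^mN^{-cLm/4}$. Since $mL/k$ exceeds a large constant, the sum of these two probabilities is at most $e^{-cT/n}$. Outside these events, using $\|f_0\|_p^p\le N^{k/L}$, we have for every $\bx$
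\[\|f_m\|_1\le\|f_m\|_p\le\big(N^{k/L-cm/4}\big)^{1/p}\le e^{-c'T/\log n}.\]
The gates after the last stage preserve constants and the mass of $f_m$. Finally, $\log\Theta=O(1+nk/\log n)$ in both ranges of $k$, so $m\Theta'\le\Xi$ for a suitable $C_1$.
\end{proof}

\section{Proof of Theorem~\ref{overlap}}\label{overlapsec}

\begin{proof}(of part (a))
We work in a representation $S^\lambda$ as in Theorem~\ref{roichman}, with $j=N-\lambda_1\ge N^{\gamma/2}=q^{50}$. Let $u$ be a $K$-invariant unit vector. For a permutation $\xi$, write $\Pi_\xi$ for the projection of the group it generates, and put $D(\xi)=I-\Pi_\xi$. Let $r=\lfloor N/q^8\rfloor$.

The first step is to find an absolute constant $c_0\in(0,1)$ such that
\begin{equation}\label{cycles}
\|\Pi_{K'}u\|^2\le\Big\langle u,\prod_s\big(I-c_0D(\xi_s)\big)u\Big\rangle
\end{equation}
for every family of at most $r$ three-cycles $\xi_s$ all of whose points lie in distinct blocks of the first frame.

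Choose $r|Y|^3$ quintuples $(x_1,\dots,x_5)$ of non-exceptional points, all with the same label in the second frame. We require that each element of $Y^3$ be the triple of first labels of $(x_1,x_2,x_3)$ for $r$ quintuples. We also require that the two blocks of each chosen point be disjoint from the two blocks of every other chosen point. This can be done greedily. The blocks of the chosen points cover at most $10rq^4$ points, so they rule out at most $20rq^5<N/(2q^2)$ candidates.

For each quintuple, let $\tau\in K$ cycle the first-frame blocks of $x_1,x_4,x_5$, and let $\tau'\in K'$ cycle the second-frame blocks of $x_1,x_2,x_3$. The only point moved by both is $x_1$. On $O=\{x_1,x_2,x_3,\tau x_1,\tau^2x_1\}$ they generate the alternating group $A_5$, and outside $O$ they commute. So $\Gamma=\langle\tau,\tau'\rangle$ is a quotient of a subgroup of $A_5\times\mathbb Z_3^2$. Its commutator subgroup is the alternating group of $O$, which contains $\zeta=(x_1\,x_2\,x_3)$. In each nontrivial irreducible representation of $\Gamma$ we have $\|\Pi_{\tau'}\Pi_\tau\|<1$, and there are only finitely many cases. Hence
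\[\Pi_\tau\Pi_{\tau'}\Pi_\tau\le I-c_0(I-\Pi_\Gamma)\le I-c_0D(\zeta).\]
The groups $\Gamma$ of different quintuples move disjoint sets, and so commute. Taking products over any subfamily of the quintuples,
\[\|\Pi_{K'}u\|^2\le\Big\|\prod\Pi_{\tau'}u\Big\|^2=\Big\langle u,\prod\Pi_\tau\Pi_{\tau'}\Pi_\tau\,u\Big\rangle\le\Big\langle u,\prod(I-c_0D(\zeta))u\Big\rangle .\]
The group $K$ is $3r$-transitive on blocks. So any family as in~\eqref{cycles} is conjugate, by one element of $K$, to a subfamily of the $\zeta$'s with the same labels. Since $u$ is $K$-invariant, \eqref{cycles} follows.

The second step allows different cycles to share blocks. Let $\xi_1,\dots,\xi_r$ be disjoint three-cycles, each having its own three points in distinct blocks. Join two of them if they meet a common block. This graph has degree at most $3q$. Give its vertices independent uniform marks in $[0,1]$, and let $J$ be the set of local minima. Then~\eqref{cycles} applies to $J$. Each vertex is in $J$ with probability at least $1/(3q+1)$, and these events are independent for vertices at mutual distance at least $3$. Every set $V$ of vertices contains $|V|/(9q^2+1)$ such vertices. Therefore $\Ex(1-c_0)^{|V\cap J|}\le(1-\theta)^{|V|}$, where $\theta=q^{-4}$. The $D(\xi_s)$ are commuting projections. Averaging~\eqref{cycles} over $J$ in a common eigenbasis gives
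\begin{equation}\label{thinned}
\|\Pi_{K'}u\|^2\le\Big\langle u,\prod_{s=1}^r\big(I-\theta D(\xi_s)\big)u\Big\rangle .
\end{equation}

Finally, let $\xi_1,\dots,\xi_r$ be uniformly random disjoint three-cycles. Inequality~\eqref{thinned} holds with probability at least $1-3rq/(N-1)\ge1/2$, and its right hand side is always nonnegative. We have $I-\theta D(\xi)=(1-\frac{2\theta}3)I+\frac\theta3(\xi+\xi^{-1})$. So the expected product is the average over a random product of $B$ disjoint three-cycles, where $B$ is binomial with parameters $r$ and $2\theta/3$. By Schur's lemma it is a scalar, and Theorem~\ref{roichman} gives
\[\|\Pi_{K'}u\|^2\le2\,\Ex\, e^{-cBj/N}\le2e^{-c'\theta rj/N}\le2e^{-j/q^{13}}\le2^{-2n^2}.\qedhere\]
\end{proof}

\begin{proof}(of parts (b) and (c))
Suppose first that $k\le N^\gamma$. Let $W_1$ and $W_2$ be the sets of tuples whose rows lie in distinct blocks of the first and second frame respectively, so that $W=W_1\cap W_2$.

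Take a random tuple from any $K$-orbit, and consider two of its rows. If they share a block of the first frame, they can share one of the second frame only when the first row is exceptional. That row is uniform among the at least $N/q$ points with its label, so this has probability at most $\eta q$. If they lie in different blocks of the first frame, the probability is at most $q/(N/q-1)\le\eta q$. Thus at most a $k^2\eta q\le N^{-6\gamma}$ fraction of each $K$-orbit lies outside $W_2$. The same holds for $K'$ and $W_1$. For real functions $f,f'$ invariant under $K,K'$ respectively, it follows that
\begin{equation}\label{generic}
|\ip f{f'}-\ip f{\one_Wf'}|\le2N^{-3\gamma}\|f\|\|f'\|.
\end{equation}

On $W$, the functions $f$ and $f'$ are given by functions $F$ on $Y^k$ and $F'$ on $(Y')^k$ of the labels of the rows. We count the tuples in $W$ with prescribed labels in both frames, one row at a time. Each row has $(1\pm\eta)N/(|Y||Y'|)$ possible values, of which at most $2kq$ are excluded by earlier rows. So these tuples have measure $(1\pm N^{-8\gamma})(|Y||Y'|)^{-k}$, and
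\begin{equation}\label{labels}
\ip f{\one_Wf'}=\Ex F\cdot\Ex F'\pm N^{-8\gamma}\,\Ex|F|\cdot\Ex|F'| .
\end{equation}
Applying~\eqref{labels} to the pairs $(\one_U,\one_{U'})$, $(\one_U,1)$ and $(1,\one_{U'})$ gives (c) for $k\le N^\gamma$.

Applying~\eqref{labels} to $(f^2,1)$ gives $\Ex F^2\le2\|f\|^2$, and similarly for $F'$. If $f$ has mean zero, then~\eqref{generic} and~\eqref{labels} for the pair $(f,1)$ give $|\Ex F|=O(N^{-3\gamma})\|f\|$. Consequently $|\ip f{f'}|=O(N^{-3\gamma})\|f\|\|f'\|$. This proves (b) for levels up to $N^\gamma$, and part (a) covers the other levels.

It remains to prove (c) for $k>N^\gamma$. Let $J$ be the projection of $L^2(X^{(k)})$ onto its constituents of level at most $\sqrt k$. The dimensions $d_\rho$ of the irreducible representations of these levels sum to at most $N^{\sqrt k}$, and $\rho$ has multiplicity at most $d_\rho$. So the trace of $J$ is at most $\Theta$. By transitivity, the kernel of $J$ with respect to $\pi$ equals this trace on the diagonal. As $J\ge0$, it is bounded by $\Theta$ everywhere, and $|\ip{\one_U}{J\one_{U'}}|\le\Theta\pi(U)\pi(U')$. Part (a) bounds the contribution of $I-J$.
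\end{proof}

\section{Proofs of Theorems~\ref{energy} and~\ref{heavy}}\label{heavysec}

The first proof removes one random wire at a time, as in the induction of Carlen, Carvalho and Loss~\cite{CCL03} for Kac's walk.

\begin{proof}(of Theorem~\ref{energy})
Let $|R|=m$, and put $\psi(w)=\Psi(w/m)$, so that $\Psi_R=\psi[R]$. For $i\in R\setminus S$ the definition gives $Q_S^{R\setminus\{i\}}=Q^R_S+Q^R_{S\cup\{i\}}$. Hence
\[\Ex_{i\in R}\Psi_{R\setminus\{i\}}=\tilde\psi[R],\qquad\tilde\psi(w)=\Ex\,\Psi\Big(\frac{w-B}{m-1}\Big),\]
where $B\in\{0,1\}$ has mean $w/m$. The argument of $\Psi$ has mean $w/m$ and variance at most $(w/m)/(m-1)^2$. Since $\Psi'$ is Lipschitz and $\Psi(y)\ge y$, we get $\tilde\psi\ge(1-C/m^2)\psi$. Also $\psi(w)\ge1/m$ for $w>0$. Therefore the function
\[\tilde\psi-\big(1-(C+1)/m^2\big)\psi-m^{-3}\one_{w>0}\]
is nonnegative. It vanishes at $0$ and, for large $m$, it is constant above $\delta m$. The operator of $\one_{w>0}$ is $I-\Pi_R$, and $m^{-3}$ exceeds the error term in Lemma~\ref{calculus}(b). So for all $m$ above a constant $m_0$,
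\[\big(1-(C+1)/m^2\big)\Psi_R\le\Ex_{i\in R}\Psi_{R\setminus\{i\}} .\]
Iterate this from $n$ down to $m_0$. If $m_0$ is large, the product of the factors is at least $1/2$. For $|R|=m_0$ we have $\Psi_R\le2(I-\Pi_R)$, because $\Psi_R\Pi_R=0$ and $\|\Psi_R\|\le2$.
\end{proof}

\begin{proof}(of Theorem~\ref{heavy})
A \emph{gadget} on an ordered tuple $\omega$ of seven wires, which we call $1,\dots,7$, consists of three gates. The first XORs $x_1x_2$ onto wire $3$. The second XORs $x_3x_4$ onto wire $5$. The third has target $4$, controls $6,7$ and $h=0$, so it only adds a key bit. Let $M_\omega$ be the operator of the gadget, and put $A_\omega=M_\omega^*M_\omega$ and $D_\omega=I-A_\omega$. These two operators lie between $0$ and $I$. Let $\bar A,\bar D$ be their averages over $\omega$.

If $D_\omega v=0$, then all eight keys send $v$ to the same vector. Changing the first key bit shows that $v$ is fixed by the negation of wire $3$. Changing the third shows that $v$ is fixed by the map that negates wire $4$ and XORs $x_3\oplus x_1x_2$ onto wire $5$. The commutator of this map with the negation of wire $2$ XORs $x_1$ onto wire $5$. Hence a vector killed by $D_\omega$ for all $\omega$ inside a set $R$ of $m_0$ wires is fixed by all gates on $R$, and so by $G_R$. As $G_R$ is a fixed finite group, $I-\Pi_R\le C\,\Ex_{\omega\subseteq R}D_\omega$. By Theorem~\ref{energy} there is a constant $b\in(0,1/4]$ with
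\begin{equation}\label{gadgetenergy}
\bar D\ge2b\,\Psi_{[n]} .
\end{equation}
Let $\Omega$ be the spectral projection of $\bar D$ for the interval $[0,b]$. Since $\|I-\Lambda\|\le2$, it suffices to prove
\begin{equation}\label{twoclaims}
\|(I-\Lambda)\Omega\|\le N^{-c}\qquad\text{and}\qquad\|(I-\Omega)\,\Ex[M^*M]\,(I-\Omega)\|\le N^{-c}.
\end{equation}

The first inequality is a decay estimate of Combes--Thomas type~\cite{CT73}. Put $F_w=I-\Lambda_w$ for $\delta n/2\le w\le\delta n$. Lemma~\ref{calculus}(b) gives $F_w\Psi_{[n]}F_w\approx F_w^2$. By~\eqref{gadgetenergy}, $\|\bar A^{1/2}F_w\|^2\le1-2b+O(N^{-\gamma/2})$, and so $\|F_{w+7}\bar AF_w\|$ obeys the same bound when $w+7\le\delta n$. By parts (b) and (c) of that lemma,
\[F_{w+7}\bar A^{t+1}\approx(F_{w+7}\bar AF_w)(F_w\bar A^t).\]
Iterating this $t=\lfloor\delta n/14\rfloor$ times gives $\|(I-\Lambda)\bar A^t\|\le2(1-2b)^t+O(nN^{-\gamma/2})$. On the range of $\Omega$, the inverse of $\bar A^t$ has norm at most $(1-b)^{-t}$, which is at most $\sqrt q$. Multiplying by $(1-b)^{-t}$ proves the first inequality.

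We turn to the second. Call an occurrence of a gadget in the layer \emph{isolated} if no other gate of the layer touches its wires. Its three gates need not be consecutive. The expected number of isolated gadgets is $\Theta(n^3\cdot n^7/n^9)=\Theta(n)$, and changing one gate changes their number by $O(1)$. Let $r=\lfloor\rho n\rfloor$ for a small constant $\rho$. By the bounded differences inequality, there are at least $r$ isolated gadgets except with probability $N^{-c}$. Given this, the tuples $\omega_1,\dots,\omega_r$ of the first $r$ of them form, by symmetry, a uniformly random sequence of disjoint tuples. Their operators commute with each other and with the other gates. Thus
\[\Ex[M^*M]\le B+N^{-c}I,\qquad B=\Ex[A_{\omega_1}\cdots A_{\omega_r}].\]
Let $s=\lfloor\rho^2n\rfloor$, and let $\nu_1,\dots,\nu_{2s}$ be independent uniform tuples. Then
\[\bar D^sB\bar D^s=\Ex\big[D_{\nu_1}\cdots D_{\nu_s}\,A_{\omega_1}\cdots A_{\omega_r}\,D_{\nu_{s+1}}\cdots D_{\nu_{2s}}\big].\]
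Call one of these $r+2s$ tuples \emph{lonely} if it is disjoint from all the others. Its factor commutes with all the other factors. Suppose that $s'$ of the $\nu$'s and $r'$ of the $\omega$'s are lonely, and note that $r'\ge r-14s\ge r/2$. Permuting the lonely tuples among their positions preserves the distribution. Averaging over these permutations replaces the product of the lonely factors by
\[\binom{r'+s'}{s'}^{-1}\sum_{|J|=s'}\ \prod_{\omega\in J}D_\omega\prod_{\omega\notin J}A_\omega ,\]
where $J$ ranges over sets of lonely tuples. The sum lies between $0$ and $\prod(D_\omega+A_\omega)=I$. So if $s'\ge s$, this average has norm at most $(s/r')^s\le(3\rho)^s$.

If $s'<s$, then at least $s/8$ of the $\nu$'s meet some $\omega$ or an earlier $\nu$. Indeed, the other non-lonely $\nu$'s are pairwise disjoint, each of them meets a later $\nu$, and a tuple meets at most seven disjoint tuples. This event has probability at most $4^s(49(r+2s)/n)^{s/8}$. Altogether $\|\bar D^sB\bar D^s\|\le(C\rho^{1/8})^s$, with $C$ independent of $\rho$. On the range of $I-\Omega$, the inverse of $\bar D^s$ has norm at most $b^{-s}$. Choosing $\rho$ with $C\rho^{1/8}\le b^2/2$ gives $\|(I-\Omega)B(I-\Omega)\|\le2^{-s}$, which proves~\eqref{twoclaims}.
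\end{proof}

\section{Odds and ends}\label{odds}

For the proof of Lemma~\ref{difflin} we use Section~\ref{tools} with $\gamma=1/100$. A \emph{differential trail} of a circuit $g_1,\dots,g_T$ is a sequence of nonzero vectors $u_0,\dots,u_T$ with $d_{g_t}(u_{t-1},u_t)>0$ for all $t$. A \emph{linear trail} is defined in the same way from $\ell$. Neither notion depends on the key. A trail is \emph{light} if all its vectors are light. We write $|u|$ for the Hamming weight.

\begin{lemma}\label{trails}
With probability at least $1-n^{-6}$, a random circuit with $T_0=n\lceil10^4\ln n\rceil$ gates has no light trail of either kind.
\end{lemma}

\begin{proof}
Consider the possible successors of $u$ under a gate with target $i$ and controls $j,l$. In a differential trail only $u_i$ can change, and only if $(u_j,u_l)\ne0$. In a linear trail only $u_j,u_l$ can change, and only if $u_i=1$. If $h$ is the XOR function or its negation, the successor is unique: $u_j\oplus u_l$ is added to $u_i$, respectively $u_i$ is added to $u_j$ and $u_l$.

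Let $u$ be light, of weight $w$, and put $\beta=1/144$. With probability at least $w/n$ a random gate meets $u$ in exactly one wire. In that case $u$ has at most three successors other than itself, all of larger weight, and with conditional probability at least $1/24$ it is not its own successor. With probability at most $3(w/n)^2$ the gate meets $u$ in more wires. Then there are at most four successors, each of weight at least $w-2$. Since $w/n\le10^{-8}$, summing over the successors $u'$ gives
\[\Ex\sum_{u'}\beta^{|u'|-w}\le1-\frac wn\Big(\frac1{24}-3\beta\Big)+\frac{12w^2}{\beta^2n^2}\le1-\frac w{100n}.\]

Fix a time $s$ and a vector $u_s$. For a trail from $s$ to $t$, put $\cA_t=\frac1n\sum_{s\le t'<t}|u_{t'}|$. The sum of $\beta^{|u_t|}e^{\cA_t/100}$ over the light trails starting at $u_s$ is a nonnegative supermartingale, and its initial value is at most $1$. The probability that it ever exceeds $n^{10|u_s|}$ is at most $n^{-10|u_s|}$. Take a union bound over $s$, $u_s$, the two kinds of trail, and the two directions of time. Reversal is allowed because gates are involutions. With probability at least $1-n^{-6}$, every segment of a light trail, read in either direction, satisfies
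\[\cA_t\le1000\,|u_s|\ln n+500\,|u_t| .\]

Suppose that a light trail spans the circuit, and let $s$ be a time at which its weight is least. Reversing time if needed, assume $s\le T_0/2$. For $t\ge s+2000\,n\ln n$ we have $\cA_t\ge2000|u_s|\ln n$, and therefore $|u_t|\ge\cA_t/1000$. So $\cA_{t+1}\ge(1+1/(1000n))\cA_t$. After another $\lceil2000\,n\ln n\rceil$ gates this forces $|u_t|>n$, a contradiction.
\end{proof}

\begin{proof}(of Lemma~\ref{difflin})
Let $L_0=T_0/n+1$, and let $\cG$ be the set of circuits whose first $T_0$ gates have no light trail. For $0\le t\le T_0$ write $\sigma=\sigma_{>t}\sigma_{\le t}$, where $\sigma_{\le t}$ consists of the first $t$ keyed gates. In this proof, norms on $X$ and $X^2$ refer to counting measure.

Call a real function $v$ on $X^2$ \emph{spread} if $\|v\|\le1$ and $\|E_Sv\|^2\le2q^2/N$ for all light $S$. Then $\|\Lambda v\|\le N^{-1/3}$ by~\eqref{coeff}. Suppose that $v_t$ is spread and depends only on the first $t$ gates and key bits. Averaging over the later key bits, and applying Theorem~\ref{heavy} to the next $n$ gates, we get
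\begin{equation}\label{spread}
\Ex\ip z{\sigma_{>t}v_t}\le N^{-c}\qquad\text{for every fixed real unit vector }z.
\end{equation}
To check that a function is spread, we use the orbits of $G_{[n]\setminus S}$ on $X^2$. Put $m=N/2^{|S|}\ge N/q$. For each pair $(y,y')$ of values on $S$ there are two orbits. One has size $m$ and consists of the pairs that agree off $S$. The other has size $m(m-1)$.

For $d_\sigma$, follow the $N$ pairs $(x,x\oplus u)$ through the circuit. Consider those whose difference first fails to be light at time $t$. Let $v_t$ be $N^{-1/2}$ times the indicator of their images under $\sigma_{\le t}$. These images lie in orbits of size $m(m-1)$, so $\|E_Sv_t\|^2\le N/(m(m-1))$ and $v_t$ is spread. Let $z$ be $N^{-1/2}$ times the indicator of the pairs with difference $u'$. On $\cG$ we have
\[d_\sigma(u,u')=\sum_{t=0}^{T_0}\ip z{\sigma_{>t}v_t}.\]

For $\ell_\sigma$, let $\chi_u(x)=N^{-1/2}(-1)^{u\cdot x}$, and let $J$ be the projection onto the span of the light characters. With $g_t$ now denoting the keyed gates, put $f_0=(I-J)\chi_u$ and $f_t=(I-J)g_tJg_{t-1}\cdots Jg_1J\chi_u$. On $\cG$ the remainder $Jg_{T_0}\cdots Jg_1J\chi_u$ is zero, so $\sigma\chi_u=\sum_t\sigma_{>t}f_t$. By Cauchy--Schwarz,
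\[\ell_\sigma(u,u')\le(T_0+1)\sum_{t=0}^{T_0}\ip{\chi_{u'}\otimes\chi_{u'}}{\sigma_{>t}(f_t\otimes f_t)} .\]
Let $f^y$ be the restriction of $f_t$ to $\{x_S=y\}$, viewed as a function of the other wires. It sums to zero, because $f_t$ has no light Fourier coefficients. So the sums of $f_t\otimes f_t$ over the two orbits belonging to $(y,y')$ are $\pm\ip{f^y}{f^{y'}}$. Hence $\|E_S(f_t\otimes f_t)\|^2\le(2/m)\|f_t\|^4\le2/m$, and $f_t\otimes f_t$ is spread.

In both displayed sums every term is nonnegative, whether or not the circuit is in $\cG$. So conditioning on $\cG$ at most doubles the bound~\eqref{spread}. Since $T_0$ is polynomial in $n$, the lemma follows.
\end{proof}

\begin{proof}(of Corollaries~\ref{strong} and~\ref{nokeys})
For (a), apply Theorem~\ref{main} to the first half of the circuit and to the reversed second half, with error $\eps_0$. Let $f$ be the density of the tuple in the middle when we go forward from $\bx$, and $f'$ its density when we go backward from $\bx'$. Then
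\[|X^{(k)}|\Pr[\sigma\bx=\bx']=\ip f{f'}\ge\Ex_\pi[\min(f,1)\min(f',1)]\ge1-2\eps_0 .\]
So every transcript of $k$ queries is at least $1-2\eps_0$ times as likely as it is for a uniform permutation. The advantage is therefore at most $2\eps_0$.

For (b), let $\eps_0$ be the error in Theorem~\ref{main}, and put $\eps_1=N^{3k}\eps_0$. If $T\ge Cnk\log n$, then $\eps_1\le\sqrt{\eps_0}$. The relative error of each transition probability is at most $N^k\eps_0$, and so is the norm of $M-\Pi$ on $L^2(X^{(k)})$. We now correct the distribution, as in Alon and Lovett~\cite{AL13}. The density of the keyed circuit on $G$ is $\mu(\sigma)=\sum_\rho d_\rho\operatorname{tr}(\rho(M)\rho(\sigma)^{-1})$. Let $\phi$ be the part of this sum that comes from the nontrivial $\rho$ of level at most $k$. It is real, and $|\phi|\le N^{2k}\|M-\Pi\|\le\eps_1$. The function $(\mu-\phi+\eps_1)/(1+\eps_1)$ is a probability density whose Fourier coefficients vanish at all these $\rho$, so it is exactly $k$-wise independent. It is at least $\mu/(1+\eps_1)$, and hence within distance $\eps_1$ of $\mu$.

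Averaging over the circuit adds at most $e^{-cT/n}$ to the total variation distances. This gives the first two claims of Corollary~\ref{nokeys}. The last claim follows from the polynomial method~\cite{BBCMW01}: the acceptance probability after $t$ quantum queries is a polynomial of degree at most $2t$ in the variables $\one[\sigma x=y]$.
\end{proof}

We end with the lower bounds mentioned in the introduction.
\begin{enumerate}
\item A keyed circuit takes at most $2^T$ values, while $|X^{(k)}|\ge(N/e)^k$. So every circuit with error at most $1/4$ has $T=\Omega(nk)$.
\item If some wire is never a target, the error is at least $1/2$. This happens for a $1-o(1)$ fraction of the circuits when $T\le\frac12n\ln n$, and for at least a $(1-1/n)^T$ fraction for every $T$.
\item The probability that two given inputs have a given nonzero output difference is a multiple of $2^{-T}$. For a uniform permutation it is $1/(N-1)$. So for $k\ge2$ the error is always at least $2^{-T}/N$.
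\item Let $k\ge2$, and take a tuple that contains $\lfloor k/2\rfloor$ pairs of rows differing only on wire $1$. A random circuit avoids that wire, and so preserves this property, with probability $(1-3/n)^T$. A uniform permutation preserves it with probability $\prod_{0\le i<\lfloor k/2\rfloor}(N-2i-1)^{-1}=2^{-\Omega(nk)}$. So bounded multiplicative error, averaged over all circuits, requires $T=\Omega(n^2k)$.
\end{enumerate}

\section{Concluding remarks}

Theorem~\ref{main} and the lower bounds show that a typical keyed circuit becomes almost $k$-wise independent at $\Theta(nk+n\log n)$ gates, for every $k\le 2^n-2$. One logarithmic factor remains undetermined. For $k\ge2$ the error beyond this point lies between $e^{-CT}$ and $e^{-cT/\log n}$, and we have not been able to decide which is closer to the truth. Accordingly, we do not know whether the factor $\log n$ in Corollary~\ref{strong}(b) is needed. In our proof it is the number of layers that a support of one wire needs in order to reach linear size.

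The optimality claims concern keyed circuits. When the gates are secret, each carries $\Theta(\log n)$ random bits, and counting gives only $\tau(1/4)=\Omega(nk/\log n)$. We do not claim that Corollary~\ref{nokeys} is optimal.

Theorem~\ref{main} does not exhibit a particular good circuit, and its constants are far from practical. It would be interesting to find an explicit family with the same parameters. It would also be interesting to know the smallest $n$ from which the equality in Theorem~\ref{gapthm} holds.

\begin{thebibliography}{99}
\bibitem{AL13} N. Alon and S. Lovett. Almost $k$-wise vs.\ $k$-wise independent permutations, and uniformity for general group actions. \emph{Theory of Computing} 9, 2013.
\bibitem{BaH26} T. Baer and J. Haah. Random unitary circuits with constant spectral gap. arXiv:2607.20919, 2026.
\bibitem{BBCMW01} R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf. Quantum lower bounds by polynomials. \emph{J. ACM} 48, 2001.
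\bibitem{BH08} A. Brodsky and S. Hoory. Simple permutations mix even better. \emph{Random Structures \& Algorithms} 32, 2008. arXiv:math/0411098.
\bibitem{BV10} W. G. Brown and L. Viola. Convergence rates for arbitrary statistical moments of random quantum circuits. \emph{Phys. Rev. Lett.} 104, 2010.
\bibitem{CLR10} P. Caputo, T. M. Liggett and T. Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23, 2010.
\bibitem{CCL03} E. A. Carlen, M. C. Carvalho and M. Loss. Determination of the spectral gap for Kac's master equation and related stochastic evolution. \emph{Acta Math.} 191, 2003.
\bibitem{CHH24} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478, 2024.
\bibitem{CT73} J.-M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.
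\bibitem{CG75} D. Coppersmith and E. Grossman. Generators for certain alternating groups with applications to cryptography. \emph{SIAM J. Appl. Math.} 29, 1975.
\bibitem{DR02} J. Daemen and V. Rijmen. \emph{The Design of Rijndael}. Springer, 2002.
\bibitem{DF26} Z. Dong and X. Fan. Spectral gaps and slow modes of Pauli rotations and random quantum circuits. arXiv:2609.40164, 2026.
\bibitem{Go96} W. T. Gowers. An almost $m$-wise independent random permutation of the cube. \emph{Combin. Probab. Comput.} 5, 1996.
\bibitem{GHP25} L. Gretta, W. He and A. Pelecanos. More efficient approximate $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. \emph{SODA}, 2025. arXiv:2406.08499.
\bibitem{HO24} W. He and R. O'Donnell. Pseudorandom permutations from random reversible circuits. arXiv:2404.14648, 2024.
\bibitem{HMMR05} S. Hoory, A. Magen, S. Myers and C. Rackoff. Simple permutations mix well. \emph{Theoret. Comput. Sci.} 348, 2005.
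\bibitem{Ka07} M. Kassabov. Symmetric groups and expander graphs. \emph{Invent. Math.} 170, 2007.
\bibitem{LTV21} T. Liu, S. Tessaro and V. Vaikuntanathan. The $t$-wise independence of substitution-permutation networks. \emph{CRYPTO}, 2021.
\bibitem{Ro96} Y. Roichman. Upper bound on the characters of the symmetric groups. \emph{Invent. Math.} 125, 1996.
\end{thebibliography}

\end{document}
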